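\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\newcommand{\E}{\mathbb{E}}
\newcommand{\Pp}{\mathbb{P}}
\newcommand{\Cl}{\mathcal{C}}
\newcommand{\one}{\mathbf{1}}

\title{Non-mean-field self-organized criticality\\ in the hierarchical forest fire model}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that the Drossel--Schwabl forest fire model on the hierarchical lattice organizes itself into a critical state whose exponents are not those of mean field theory. Trees grow at rate $1$, lightning strikes them at rate $\lambda$, and fire passes between two trees at distance $r$ with probability of order $r^{-d-\alpha}$. We take $d/3<\alpha<d$ and a large scale ratio $L$. In the stationary state, with no tuning of parameters, the probability that a strike burns at least $k$ trees lies between constant multiples of $k^{-\gamma-\varepsilon}$ and $k^{-\gamma}$, where $\gamma=(d-\alpha)/(d+\alpha)$ and $\varepsilon=O(\log\log L/\log L)$. The bounds hold throughout the regime in which $\lambda$ tends to $0$ while the total lightning rate diverges. In a large enough system they extend almost up to the cutoff $\lambda^{-(d+\alpha)/2\alpha}$. For the mean field model of R\'ath and T\'oth the tail exponent is $1/2$ and the cutoff is $\lambda^{-2}$. The stationary distribution is not explicit, so the proof rests on two percolation estimates that hold for every configuration of trees.
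\end{abstract}

\section{Introduction}

We determine the fire size exponent of a spatial forest fire model below its expected upper critical dimension, up to an error that vanishes as the scale ratio of the lattice grows. The model is that of Drossel and Schwabl \cite{DS}, with long-range spread of fire, on the hierarchical lattice. It is defined in \S\ref{SS: problem}.

Self-organized criticality of forest fires is well understood in mean field \cite{RT,CRY,Crane}, where the cluster size has a tail of order $k^{-1/2}$. That theory was developed as a tractable substitute for spatial models, in which simulations suggest different exponents in low dimensions \cite{CDS}. To our knowledge, no exponent other than $1/2$ has been established for a forest fire that holds itself at a percolation threshold. Here we obtain exponents arbitrarily close to any given number in $(0,1/2)$.

\subsection{Problem statement and main results}\label{SS: problem}

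Fix integers $d\ge1$ and $L\ge2$, and let $M=L^d$. The set of sites is $\mathbb{H}_N=\{1,\dots,M\}^N$. For $0\le n\le N$, an \emph{$n$-box} is a set of $M^n$ sites that share their last $N-n$ coordinates. Two distinct sites are at distance $L^n$ if the smallest box containing both is an $n$-box.

A \emph{configuration} is a set $\eta\subseteq\mathbb{H}_N$, whose elements are called \emph{trees}. Fix $\alpha>0$ and $\beta>0$, and put
\[ J_n=\beta L^{\alpha}\,L^{-n(d+\alpha)}\,,\qquad 1\le n\le N\,.\]
We define a random graph on $\eta$ as follows. For each $n\ge1$, any two trees in the same $n$-box are joined by an \emph{edge of level $n$} with probability $1-e^{-J_n}$, all independently. Thus trees at distance $r$ are adjacent with probability of order $r^{-d-\alpha}$. Since $J_1=\beta/M$, the condition $\beta>1$ makes a fully occupied $1$-box supercritical. Write $\Cl(x)$ for the connected component, or \emph{cluster}, of $x$, with $\Cl(x)=\emptyset$ if $x$ is vacant.

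The \emph{forest fire} is the following Markov chain on configurations. A tree grows at each vacant site at rate $1$. Each tree $x$ is struck by lightning at rate $\lambda>0$. When this happens the graph is sampled afresh and all the trees of $\Cl(x)$ are removed. The chain is irreducible. We write $\Pp$ and $\E$ for the law of a stationary configuration together with a graph sampled on it, and $\Cl$ for the cluster of a fixed site. So $|\Cl|$ is the number of trees burned by a strike at that site.

Define
\[ \gamma=\frac{d-\alpha}{d+\alpha}\,,\qquad k_n=L^{n(d+\alpha)/2}\,,\qquad
k_*=\min\left\{\lambda^{-1/(1-\gamma)},\,(\lambda M^N)^{1/(2\gamma)}\right\}.\]
For $\alpha<d$ we have $k_*\to\infty$ exactly when $M^{-N}\ll\lambda\ll1$. This is the asymptotic regime studied in mean field in \cite{RT}. For an $n$-box $B$, let $R(B)$ be the size of the largest cluster formed in $B$ by the edges of level at most $n$.

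\begin{theorem}\label{T: main}
Let $d/3<\alpha<d$ and $\beta>1$. There are constants $L_0$ and $A_0$, depending only on $d,\alpha,\beta$, with the following property. Let $L\ge L_0$ and $\varepsilon=A_0\log\log L/\log L$. Then there are $c_L>0$ and $C_L<\infty$, independent of $N$ and $\lambda$, such that whenever $k_*\ge C_L$ we have
\begin{align}
\Pp(|\Cl|\ge k)&\le C_L\,k^{-\gamma}&&\text{for } 1\le k\le k_*\,,\label{eq: main upper}\\
\Pp(|\Cl|\ge k)&\ge c_L\,k^{-\gamma-\varepsilon}&&\text{for } 1\le k\le k_*^{1-\varepsilon}\,.\label{eq: main lower}
\end{align}
Moreover $\frac{\beta-1}{4\beta}\le\lambda\,\E|\Cl|\le1$, and every $n$-box $B$ with $k_n\le k_*^{1-\varepsilon}$ satisfies
\begin{equation}\label{eq: main box}
c_L\,k_n^{1-\varepsilon}\;\le\;1+\E R(B)\;\le\;C_L\,k_n\,.
\end{equation}
\end{theorem}

The condition $\alpha>d/3$ says that $\gamma<1/2$. Hence for large $L$ the bound \eqref{eq: main lower} excludes the mean field exponent. Neither $\gamma$ nor the fractal dimension $(d+\alpha)/2$ in \eqref{eq: main box} depends on $\beta$. In any limit with $M^{-N}\ll\lambda\ll1$, the two tail bounds hold for all $k$.

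If $\lambda\ge L^{-\alpha N}$ then $k_*=\lambda^{-(d+\alpha)/2\alpha}$. In that case $k_*$ is the true cutoff of the power law, because Markov's inequality gives $\Pp(|\Cl|\ge k)\le(k_*/k)^{1-\gamma}k^{-\gamma}$. The proof of Theorem~\ref{T: main} is given in Section~\ref{S: proof}.

\subsection{Background: mean field forest fires}

R\'ath and T\'oth \cite{RT} added lightning to the Erd\H{o}s--R\'enyi process. In their model a strike deletes the edges of a cluster. They showed that for rare lightning the limiting cluster size distribution has a tail of order $k^{-1/2}$ at all times after gelation. With a fixed small lightning rate $\lambda$, their stationary solution is cut off at sizes of order $\lambda^{-2}$. The exponent $1/2$ also appears in frozen percolation, on the binary tree \cite{Aldous} and on the complete graph \cite{Rath,RSY}.

Crane, R\'ath and Yeo \cite{CRY} observed that the edges of the R\'ath--T\'oth model are conditionally independent given the ages of the vertices. This reduces the limiting dynamics to an equation for the age distribution, which Crane \cite{Crane} proved to be well-posed. In that description, self-organized criticality means that the leading eigenvalue of a single branching operator stays at $1$.

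In our model the set of trees plays the role of the ages. One could instead let each tree draw its edges at birth and keep them until it burns. The argument of \cite{CRY} shows that this gives the same process of configurations. Each level of the hierarchy is a mean field graph, whose vertices are the clusters of the level below. There is now a branching operator in every box, and the dynamics must regulate all of them at once.

\subsection{Relation to critical hierarchical percolation}

Hutchcroft \cite{Hvol} proved that ordinary percolation on the hierarchical lattice, tuned to its critical point, has a cluster size tail of order $k^{-\gamma}$ when $d/3<\alpha<d$. His theorem holds for every $L$. Theorem~\ref{T: main} says that the forest fire finds this exponent by itself, up to the error $\varepsilon$.

This does not follow from the static theory. Fires make the configuration dependent on all scales, and we know no correlation inequality for its stationary law. A priori a box might spend nearly all its time far below criticality and burn in short bursts. It would then contain far fewer large clusters on average than a critical box does.

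We therefore prove two estimates that hold for \emph{every} configuration. Proposition~\ref{P: small} says that clusters much smaller than $k_n$ in the $n$-boxes cannot make the next level critical. This forces fires to pass through clusters of size at least of order $k_n$. Proposition~\ref{P: growth} limits the speed at which new trees can build such clusters. In the stationary state they must then be present for a substantial fraction of the time. Proposition~\ref{P: growth} is the main new ingredient.

Some of the tools have static antecedents. Proposition~\ref{P: one level} is an exponential version, for graphs with vertex weights, of the fluctuation argument of Aizenman, Kesten and Newman \cite{AKN} and of Hutchcroft's two-ghost inequality \cite{Hpow}. Proposition~\ref{P: small} is an analogue, uniform in the configuration, of the negligibility of mesoscopic clusters in \cite{Hvol}. The idea in \S\ref{SS: upper}, that an excess of large clusters is passed up the hierarchy, also underlies \cite{Htwo}.

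\subsection{Related work on lattice forest fires}

D\"urre \cite{Durre} constructed the forest fire on $\mathbb{Z}^d$ for fixed $\lambda$. On $\mathbb{Z}$ the limit $\lambda\to0$ is understood \cite{BJ,BF}, but there is no percolation transition and the density of trees tends to $1$. On $\mathbb{Z}^2$ the process in which infinite clusters burn instantly does not exist \cite{KMS}, and large simulations cast doubt on simple scaling in the stationary state \cite{Grassberger}. For the nearest-neighbour model in higher dimensions even the existence of that process is open; see \cite{RSY} for a recent account.

\subsection{Open questions}

We do not know whether Theorem~\ref{T: main} holds with $\varepsilon=0$, or for small $L$. The error arises because Proposition~\ref{P: growth} loses a power of $\log L$ at each level. Our proof does not cover long-range models on $\mathbb{Z}^d$, where the levels are not mean field graphs. Nor does it cover the version with edge dynamics, where the ages supply unbounded weights.

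\section{Proof of Theorem~\ref{T: main}}\label{S: proof}

\subsection{Notation and two general facts}

Put $a=\alpha/d\in(1/3,1)$. Constants $c,C$ depend only on $a$ and $\beta$, constants $C_p$ may also depend on $p$, and $c_L,C_L$ may depend on $d$ and $L$ as well. We always assume that $M$ is large in terms of $a$ and $\beta$. We have
\[ J_{n+1}=\frac{\beta}{Mk_n^2}\,,\qquad \frac{k_n}{M^n}=k_n^{-\gamma}\,,\qquad \frac{k_n^2}{M^n}=M^{an}=k_n^{1-\gamma}\,,\]
and
\begin{equation}\label{eq: long edges}
\sum_{j>n}J_jM^j\le2\beta M^{-an}\qquad(n\ge0)\,.
\end{equation}
Both terms in the definition of $k_*$ equal $k_N$ when $\lambda=M^{-aN}$, so $k_*\le k_N$ for all $\lambda$. We fix $\delta=(8\beta)^{-2}$.

An \emph{$n$-cluster} is a component of the graph formed by the edges of level at most $n$. It lies inside an $n$-box. The $n$-cluster of $x$ is denoted by $K_n(x)$, which is empty if $x$ is vacant. We write $\E_\eta$ for expectation over the graph on a fixed configuration $\eta$. Given that certain sets are $n$-clusters, the edges among the remaining trees and all the edges of level greater than $n$ are still independent with their original laws. We use this fact repeatedly.

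\begin{lemma}\label{L: moments}
Consider a finite random graph with independent edges, and a function $\phi\ge0$ on sets of vertices. Suppose that the clusters $A$ of every induced subgraph satisfy $\E\sum_A\phi(A)^q\le C_qb^q$ for all integers $q\ge1$. Then $\|\sum_A\phi(A)\|_p\le C_p'\,b$ for all $p\ge1$, where $C'_p$ depends only on $p$ and the constants $C_q$.
\end{lemma}
\begin{proof}
For integer $p$, expand the $p$th power and group the terms according to which clusters coincide. Conditioning on distinct clusters one at a time gives
\[ \E\sum_{A_1,\dots,A_r\text{ distinct}}\ \prod_i\phi(A_i)^{q_i}\le\prod_iC_{q_i}b^{q_i}\,.\qedhere\]
\end{proof}

The second fact is Hutchcroft's universal tightness theorem \cite[Theorem 2.2]{Hpow}. Let $R$ be the size of the largest cluster in a finite random graph with independent edges, and let $\mu=\min\{j:\Pp(R\ge j)\le1/e\}$. The theorem gives $\Pp(R\ge t\mu)\le e^{-t/9}$ for all $t\ge1$. By definition $\Pp(1+R\ge\mu)>1/e$. So $g=1+\E R$ is comparable to $\mu$, and
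\begin{equation}\label{eq: tightness}
\|R\|_p\le C_p\,g\,,\qquad \Pp(1+R\ge cg)\ge1/e\,.
\end{equation}

\subsection{One mean field level}

In this section a finite set of trees is partitioned into deterministic \emph{pieces}, each regarded as connected. Any two trees are joined with probability $1-e^{-J}$, independently, so that the clusters are unions of pieces. We assume that $J|P|\le1$ for every piece $P$, and that $\kappa>0$ satisfies
\begin{equation}\label{eq: kappa}
J\kappa^2\le\frac12\,,\qquad J\sum_{|P|\le\kappa}|P|^2\le\frac12\,.
\end{equation}
A piece is \emph{heavy} if $|P|>\kappa$ and \emph{light} otherwise. A cluster is \emph{heavy} if it contains a heavy piece. For a heavy cluster $A$, let $m(A)$ be the total size of the other heavy clusters that are at least as large as $A$. Define
\[ G_0=J\sum_{A\text{ not heavy}}|A|^2\,,\qquad \Xi=\max_{A\text{ heavy}}J\sqrt{\kappa|A|}\;m(A)\,,\]
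with $\Xi=0$ if there is no heavy cluster.

\begin{proposition}\label{P: one level}
For all $p\ge1$ we have $\|G_0\|_p\le C_p$ and $\|\Xi\|_p\le C_p\log^2(1/J\kappa^2)$.
\end{proposition}

\begin{proof}
We explore clusters as follows. At each step we process the first discovered but unprocessed tree, in some fixed order. To process it, we \emph{test} whether it is adjacent to each undiscovered piece. A test of $P$ succeeds with probability $p_P=1-e^{-J|P|}\in[J|P|/2,J|P|]$, and then $P$ is discovered. For any real function $\phi$ on pieces,
\begin{equation}\label{eq: supermartingale}
\exp\Big(\sum_{\text{successful tests}}\phi(P)-\sum_{\text{tests}}p_P\,(e^{\phi(P)}-1)\Big)
\end{equation}
is a supermartingale. One choice is $\phi_0(P)=\one(|P|\le\kappa)\,|P|/4\kappa$. Since $e^x-1\le\frac65x$ on $[0,\frac14]$, condition \eqref{eq: kappa} shows that for $\phi=\phi_0$ each processed tree adds at most $\frac35\cdot\frac1{4\kappa}$ to the second sum.

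\emph{Step 1: light clusters.} Let $\hat P$ be the cluster of a light piece $P$ in the graph restricted to light pieces. Taking $\phi=\phi_0$ gives
\[ \E e^{|\hat P|/10\kappa}\le e^{|P|/4\kappa}\le1+|P|/\kappa\,.\]
Hence $\E|\hat P|^q\le C_q\kappa^{q-1}|P|$ for $q\ge1$. The clusters $A$ of the restricted graph therefore satisfy
\[ \E\sum_A(J|A|^2)^q=J^q\sum_{P\text{ light}}|P|\,\E|\hat P|^{2q-1}\le C_q\,.\]
The same holds for any subcollection of the light pieces. Every cluster that is not heavy is a cluster of the restricted graph, so Lemma~\ref{L: moments} bounds the moments of $G_0$.

\emph{Step 2: a marked set.} Fix $v\ge\kappa$ and mark each piece $P$ independently with probability $1-e^{-|P|/v}$. Let $\Gamma$ be the union of the clusters containing a mark, and let $H$ be the total size of the heavy pieces in $\Gamma$. Explore $\Gamma$, treating the marks as initial tests. In the bound above they count as at most $1/Jv$ additional trees. Taking $\phi=\phi_0$ gives
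\[ \E\exp\Big(\frac1{4\kappa}\Big(\frac25|\Gamma|-H-\frac{3}{5Jv}\Big)\Big)\le1\,.\]
Put $t(v)=\min(J\sqrt{\kappa v},1/\kappa)$ and $\vartheta=t(v)/8$. Then $4\kappa\vartheta\le1$ and $\vartheta/Jv\le1$, so by Jensen's inequality
\begin{equation}\label{eq: marked light}
\E\exp\big(\vartheta(\tfrac25|\Gamma|-H)\big)\le e\,.
\end{equation}

\emph{Step 3: two explorations of one cluster.} Fix a heavy piece $P_0$ and explore its cluster $A$. Let $I$ be the number of successful tests of heavy pieces, and let $\Lambda$ be the sum of $p_P$ over all tests of heavy pieces. Let $0<\sigma\le1/2$. By \eqref{eq: supermartingale}, the variable $X_1=(1-\sigma)^Ie^{\sigma\Lambda}$ has mean at most $1$.

Now condition on $\Gamma$, and suppose that it does not contain $P_0$. The edges outside $\Gamma$ have their original law, so we can explore $A$ in the complement of $\Gamma$. This exploration is the same as the first, except that it omits the failed tests of pieces in $\Gamma$. So $\Lambda$ is reduced by
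\[ D=|A|\sum_{P\subseteq\Gamma\text{ heavy}}p_P\;\ge\;\tfrac12J|A|H\,,\]
and $X_2=(1+\sigma)^Ie^{-\sigma(\Lambda-D)}$ has conditional mean at most $1$. Applying the Cauchy--Schwarz inequality to $\sqrt{X_1X_2}$ we obtain
\[ \E\big[(1-\sigma^2)^{I/2}e^{\sigma D/2}\,;\,P_0\not\subseteq\Gamma\big]\le1\,.\]
Let $\mathcal{E}$ be the event that $P_0\not\subseteq\Gamma$ and $v\le|A|<2v$. On this event $I\le2v/\kappa$. Choose $\sigma=4\vartheta/Jv\le\frac12\sqrt{\kappa/v}$. Then $(1-\sigma^2)^{I/2}\ge e^{-1/2}$ on $\mathcal{E}$, and so $\E[e^{\vartheta H};\mathcal{E}]\le e^{1/2}$. Combining this with \eqref{eq: marked light} by Cauchy--Schwarz gives $\E[e^{\vartheta|\Gamma|/5};\mathcal{E}]\le C$.

Finally we average over the marks, given a graph with $v\le|A|<2v$. The cluster $A$ is unmarked with probability at least $e^{-2}$. Independently, each cluster counted in $m(A)$ is marked with probability at least $1/2$. By Jensen's inequality,
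\begin{equation}\label{eq: one root}
\E\big[\exp\big(c\,t(|A|)\,m(A)\big)\,;\,v\le|A|<2v\big]\le C\,.
\end{equation}

\emph{Step 4: the union bound.} Let $\Xi'$ be the maximum of $t(|A|)m(A)$ over heavy clusters, and let $r$ be the number of heavy pieces. Suppose $\Xi'>0$. Since $t(|A|)\ge J\kappa$, every heavy cluster has $m(A)\le\Xi'/J\kappa$. A maximizing cluster has $|A|\le m(A)$, so $|A|/\kappa\le\Xi'/J\kappa^2$. The smallest heavy cluster has $m(A)\ge r\kappa/2$, so $r\le2\Xi'/J\kappa^2$.

Sum \eqref{eq: one root} over all heavy $P_0$ and all $v=2^j\kappa$ with $j\ge0$, using the weights $2^{-j}/r$. We obtain
\[ \E\Big[e^{c\,\Xi'}\,\frac{(J\kappa^2)^2}{2\,\Xi'^2}\,;\,\Xi'>0\Big]\le C\,.\]
Hence $\E e^{c\,\Xi'/2}\le C(J\kappa^2)^{-2}$, and $\|\Xi'\|_p\le C_p\log(1/J\kappa^2)$.

It remains to compare $\Xi$ with $\Xi'$. If $t(|A|)=1/\kappa$ and $m(A)>0$, then $|A|\le m(A)\le\kappa\Xi'$, so $J\sqrt{\kappa|A|}\,m(A)\le\Xi'^{3/2}$. Therefore $\Xi\le\Xi'+\Xi'^{3/2}$.
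\end{proof}

\subsection{Small clusters are negligible in every configuration}

For an $n$-box $B$ define
\[ T_n(u)=\max_{\eta\subseteq B}\ \E_\eta\sum_{K}|K|^2\,\one(|K|\le u)\,,\]
where $K$ ranges over the $n$-clusters in $B$.

\begin{proposition}\label{P: small}
\begin{enumerate}
\item[(a)] For $0\le n\le N$ and $0<u\le k_n$ we have $T_n(u)\le2k_n^{3/2}u^{1/2}$.
\item[(b)] Let $n<N$, $k=k_n$ and $J=J_{n+1}$. Fix any configuration in an $(n+1)$-box. Its $(n+1)$-clusters can be divided into \emph{minor} and \emph{major} ones, and there is a random variable $Z\ge1$ with $\|Z\|_p\le C_p\log^2M$ for all $p\ge1$, so that the following holds. The sizes $s_1\ge s_2\ge\cdots$ of the major clusters are at least $k$, and
\begin{equation}\label{eq: structure}
J\sum_{A\text{ minor}}|A|^2\le Z\,,\qquad J\sqrt{ks_i}\,(s_1+\dots+s_{i-1})\le Z\quad(i\ge2)\,.
\end{equation}
\end{enumerate}
\end{proposition}

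We set $s_i=0$ when there are fewer than $i$ major clusters. Two consequences of \eqref{eq: structure} will be useful. Applying it to the last $i$ with $s_i\ge u$, and then summing over dyadic scales, gives for $u\ge k$
\begin{equation}\label{eq: consequences}
\sum_{i\ge2}s_i\one(s_i\ge u)\le\frac{Z}{J\sqrt{ku}}\,,\qquad
J\sum_{i\ge2}s_i^2\,\one(s_i\le u)\le CZ\sqrt{\frac uk}\,.
\end{equation}

\begin{proof}
Part (a) is trivial for $n=0$. We assume (a) at level $n$, and deduce (b) at level $n$ and then (a) at level $n+1$.

Take the $n$-clusters in the $(n+1)$-box as pieces. They satisfy $J|P|\le JM^n\le1$. For $0<b\le1$ put $W(b)=J\sum_{|P|\le bk}|P|^2$. By (a), in every configuration,
\[ \E_\eta\sum_{|P|\le bk}(J|P|^2)^q\le(\beta b^2/M)^{q-1}\cdot2\beta\sqrt b\le(2\beta\sqrt b)^q\,.\]
Lemma~\ref{L: moments} gives $\|W(b)\|_p\le C_p\sqrt b$. Let $b_*$ be the largest $b\in\{1,\frac12,\frac14,\dots\}$ with $W(b)\le1/2$. For such $b$ we have $\Pp(b_*<b)\le C_pb^{p/2}$ for every $p$, and so $\|1/b_*\|_p\le C_p$.

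Apply Proposition~\ref{P: one level} conditionally on the pieces, with $\kappa=b_*k$. Call a cluster major if it is heavy and has size at least $k$. The second expression in \eqref{eq: structure} is then at most $\Xi/\sqrt{b_*}$. Applying the definition of $\Xi$ to the smallest heavy cluster shows that the heavy minor clusters have total size at most $k+\Xi/J\kappa$. So the first expression is at most $G_0+Jk^2+\Xi/b_*$. We may take $Z=1+G_0+\Xi/b_*$. Since $J\kappa^2=\beta b_*^2/M$, this has the required moments, and (b) follows.

For $k\le u\le k_{n+1}$, the bounds \eqref{eq: structure} and \eqref{eq: consequences} give
\begin{equation}\label{eq: T step}
T_{n+1}(u)\le u^2+C(\log M)^2\,Mk^{3/2}u^{1/2}\,.
\end{equation}
By monotonicity in $u$, the same bound with a larger $C$ holds for $\delta k\le u\le k$.

Now let $u\le\delta k$. Condition on $K=K_n(x)$. The cluster $K_{n+1}(x)$ consists of $K$ together with those $(n+1)$-clusters of $\eta\setminus K$ that are joined to $K$ by an edge of level $n+1$. If $|K_{n+1}(x)|\le u$ then all these parts have size at most $u$. Summing over $x$ gives
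\[ T_{n+1}(u)\le MT_n(u)\big(1+JT_{n+1}(u)\big)\,.\]
Here $JMT_n(u)\le2\beta\sqrt\delta=1/4$. Thus $T_{n+1}(u)\le\frac43MT_n(u)$, and \eqref{eq: T step} holds in this range too.

In \eqref{eq: T step} we have $u^2\le k_{n+1}^{3/2}u^{1/2}$. Also $k_{n+1}^{3/2}=M^{3(1+a)/4}k^{3/2}$, and $3(1+a)/4>1$ because $a>1/3$. For large $M$ the second term is therefore at most $k_{n+1}^{3/2}u^{1/2}$ as well. This proves (a) at level $n+1$.
\end{proof}

\subsection{A bound on the speed of growth}

A new tree merges the clusters that it touches. We measure this effect with two probes. Fix a configuration $\eta$, an $n$-box $B$ and a site $x\in B$. Place two additional trees at $x$, each with its own independent edges of every level, and let $K$ and $K'$ be their $n$-clusters. Define
\begin{align*}
\mathcal{N}(B)&=\sum_{x\in B}\E_\eta\big[\,|K|\wedge|K'|\,;\,K\ne K'\big]\,,\\
\mathcal{S}(B)&=\sum_{x\in B}\E_\eta\big[\,|K|\,|K'|\,;\,K\ne K'\big]\,.
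\end{align*}
Let $g(B)=1+\E_\eta R(B)$, computed without the probes.

\begin{proposition}\label{P: growth}
For every configuration and every $n$-box $B$,
\[ \mathcal{N}(B)\le D_nM^n\,,\qquad \mathcal{S}(B)\le D_nM^n\,g(B)\,,\qquad\text{where } D_n=(\log M)^{Cn}\,.\]
\end{proposition}

Only the second inequality is used later. The first is needed to carry the induction through strongly supercritical boxes.

\begin{proof}
For $n=0$ we have $\mathcal{N}(B)=\mathcal{S}(B)=1$. Assume the result at level $n$, and let $B$ be an $(n+1)$-box made up of the $n$-boxes $B_1,\dots,B_M$. We measure all sizes in units of $k=k_n$. In these units the coupling of level $n+1$ is $J=\beta/M$, and \eqref{eq: structure} and \eqref{eq: consequences} hold with $k=1$.

Place the probes at $x\in B_i$ and condition on their $n$-clusters $K\ne K'$, of sizes $w$ and $w'$. Let $A$ and $A'$ be their $(n+1)$-clusters. Apply Proposition~\ref{P: small}(b) to the remaining configuration $\eta\setminus(K\cup K')$. Each of its clusters, of size $s$ say, attaches to $K$ with probability $1-e^{-Jws}$ and to $K'$ with probability $1-e^{-Jw's}$, all independently. If $A\ne A'$ then no cluster attaches to both, and $A$ and $A'$ consist of $K$ and $K'$ together with the attached clusters. Write $\tilde\E$ for expectation over the attachments only.

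\emph{Step 1: averaging over the attachments.} Put
\[ \xi=Js_1\,,\qquad G=J\sum_{A''\text{ minor}}|A''|^2+J\sum_{j\ge2}s_j^2\,.\]
By \eqref{eq: structure} and \eqref{eq: consequences} we have $1+G\le CZ(1+\sqrt{s_2})$ and $\xi\sqrt{s_2}\le Z$. Also $s_2\le s_1$, and $s_1\le M$ when $\xi\le1$. Hence
\begin{equation}\label{eq: G}
\begin{aligned}
&1+G\le CZ^2&&\text{if }\xi>1\,,\\
&(1+G)\xi\le CZ^2\,,\quad(1+G)^2\le CZ^2(1+s_1)\le CZ^2M&&\text{if }\xi\le1\,.
\end{aligned}
\end{equation}
Let $Y$ be the size of $K$ plus the sizes of all clusters attached to it other than the first major cluster. Define $Y'$ likewise. These variables are independent of each other and of the attachments of the first major cluster. They satisfy $\tilde\E Y\le w(1+G)$ and $\tilde\E Y'\le w'(1+G)$. When $A\ne A'$, the first major cluster attaches to at most one of $K$ and $K'$. Moreover
\[ (1-e^{-w'\xi})\,we^{-w\xi}\le\min(w,\,w',\,ww'\xi)\,,\]
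and the same holds with $w$ and $w'$ exchanged. Therefore
\[ \tilde\E\big[|A||A'|;A\ne A'\big]\le ww'(1+G)^2+2s_1(1+G)\min(w,\,w',\,ww'\xi)\,,\]
and \eqref{eq: G} gives
\begin{equation}\label{eq: product step}
\tilde\E\big[|A||A'|;A\ne A'\big]\le CZ^4\big(ww'+s_1(w\wedge w')+\one(\xi\le1)\,s_1ww'\big)\,.
\end{equation}

Next we bound $|A|\wedge|A'|$ on the event $A\ne A'$. Suppose $w\le w'$. If the first major cluster does not attach to $K$ then the minimum is at most $Y$. Otherwise that cluster does not attach to $K'$, and the minimum is at most $Y'$. Thus
\begin{equation}\label{eq: min crude}
\tilde\E\big[|A|\wedge|A'|;A\ne A'\big]\le(1+G)\big(w+w\xi e^{-w'\xi}w'\big)\le2(1+G)(w\wedge w')\,.
\end{equation}

When $\xi\le1$ we need a second bound. Let $Y_0$ and $Y_0'$ be defined like $Y$ and $Y'$, but counting only minor clusters, so that $\tilde\E Y_0\le2Zw$ and $\tilde\E Y_0'\le2Zw'$. Let $U$ and $U'$ be the sets of indices of the major clusters attached to $K$ and to $K'$. On the event $A\ne A'$ these sets are disjoint, and
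\[ |A|\wedge|A'|\le Y_0\wedge Y_0'+Y_0\one(U'\ne\emptyset)+Y_0'\one(U\ne\emptyset)+\sum_{j\in U,\;l\in U',\;j\ne l}s_j\wedge s_l\,.\]
We have $J\sum_js_j\le1+Z$ by \eqref{eq: consequences}. So the first three terms have total mean at most $CZ^2(w\wedge w'+ww')$. The last term has mean at most
\[ 2ww'J^2\sum_{l\ge2}s_l^2\sum_{j<l}s_j\;\le\;2ww'ZJ\sum_{l\ge2}s_l^{3/2}\;\le\;Cww'Z^2\log M\,,\]
where we applied \eqref{eq: consequences} on each dyadic scale between $1$ and $M$. Combining this with \eqref{eq: G} and \eqref{eq: min crude} gives, in all cases,
\begin{multline}\label{eq: min step}
\tilde\E\big[|A|\wedge|A'|;A\ne A'\big]\\
\le CZ^2\log M\,\Big(w\wedge w'+\one(\xi\le1)\min\big(ww',\,M(w\wedge w')\big)\Big)\,.
\end{multline}

\emph{Step 2: the probability that $\xi\le1$.} Write $g=g(B)/k$ and $g_j=g(B_j)/k$, so that $g_j\le g$. Define
\[ t_i=1+\frac1M\sum_{j\ne i}(g_j\wedge M)\,.\]
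Then $Mt_i\ge\sum_j(g_j\wedge M)$, which implies
\begin{equation}\label{eq: t sum}
\sum_{i}\frac{g_i\wedge M}{t_i}\le M\,.
\end{equation}
The boxes $B_j$ with $j\ne i$ are not affected by our conditioning. Let
\[ \Sigma=\sum_{j\ne i}\min\Big(\frac{1+R(B_j)}{k},\,M\Big)\,.\]
Its terms are independent and lie in $[0,M]$. By \eqref{eq: tightness} the $j$th term has mean at least $c(g_j\wedge M)$. Hence $\E_\eta e^{-\Sigma/M}\le Ce^{-ct_i}$.

On the other hand, suppose $\xi\le1$. By \eqref{eq: structure} and \eqref{eq: consequences}, the clusters of size at least $1$ then have total size at most $s_1+2Z/J\le3ZM$. It follows that $\Sigma\le5ZM$. So $\xi\le1$ forces either $\Sigma\le ct_iM/2$ or $Z\ge ct_i/10$. Given $K$ and $K'$, its probability is therefore at most $C(\log M)^6\,t_i^{-3}$.

\emph{Step 3: averaging over the remaining graph.} Removing trees can only decrease the largest cluster, so \eqref{eq: tightness} gives $\|s_1\|_p\le C_pg$. Recall also that $s_1\le M$ when $\xi\le1$. Take expectations in \eqref{eq: product step} and \eqref{eq: min step}, using H\"older's inequality and Step 2. The resulting bounds depend on $K$ and $K'$ only through $w$ and $w'$. We average them over $K$ and $K'$, sum over $x$, and return to the original units. With $\ell=(\log M)^C$ we obtain
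\begin{align*}
\mathcal{N}(B)&\le\ell\sum_i\Big(\mathcal{N}(B_i)+\frac1{t_i}\min\big(\mathcal{S}(B_i)/k,\,M\mathcal{N}(B_i)\big)\Big)\,,\\
\mathcal{S}(B)&\le\ell\sum_i\Big(\mathcal{S}(B_i)+g(B)\,\mathcal{N}(B_i)+\frac{g\wedge M}{t_i}\,\mathcal{S}(B_i)\Big)\,.
\end{align*}
By the induction hypothesis $\mathcal{N}(B_i)\le D_nM^n$ and $\mathcal{S}(B_i)\le D_nM^nkg_i$. Since $g_i\le g$, we have $g_i(g\wedge M)\le g(g_i\wedge M)$. Now \eqref{eq: t sum} yields
\[ \mathcal{N}(B)\le2\ell D_nM^{n+1}\,,\qquad \mathcal{S}(B)\le3\ell D_nM^{n+1}g(B)\,.\]
The constant in $\ell$ does not depend on $n$, so this completes the induction.
\end{proof}

\subsection{Upper bounds in the stationary state}\label{SS: upper}

The stationary law is invariant under the isometries of $\mathbb{H}_N$, which act transitively on sites. Write $K_n$ for the $n$-cluster of the fixed site, and let $\varphi$ be the probability that this site is vacant. Equating the rates at which it grows a tree and burns gives
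\begin{equation}\label{eq: balance}
\lambda\,\E|\Cl|=\varphi\le1\,.
\end{equation}
Define $q_n=\Pp(|K_n|>\delta k_n)$, and $r_n=\E R(B)/M^n$ for an $n$-box $B$.

\begin{lemma}\label{L: hot}
For $0\le n<N$ we have $\max(q_n,r_n)\le C(\log M)^2k_n^{-\gamma}+k_*^{-\gamma}$. Also $r_N\le k_*^{-\gamma}$.
\end{lemma}
\begin{proof}
Apply Proposition~\ref{P: small}(b) in an $(n+1)$-box. By \eqref{eq: structure} and \eqref{eq: consequences}, the $(n+1)$-clusters of size greater than $\delta k_n$ have total size at most $s_1+CZMk_n$. They contain every $n$-cluster of size greater than $\delta k_n$. Dividing by $M^{n+1}$ gives
\[ q_n\le r_{n+1}+C(\log M)^2k_n^{-\gamma}\,.\]
Clearly $r_n\le q_n+\delta k_n^{-\gamma}$. At the top level $R(\mathbb{H}_N)^2\le\sum_x|\Cl(x)|$, so \eqref{eq: balance} gives $r_N\le(\lambda M^N)^{-1/2}\le k_*^{-\gamma}$. Iterate these inequalities and sum the geometric series.
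\end{proof}

\begin{lemma}\label{L: through large}
For $0\le n\le N$ and $1\le u\le\infty$,
\[ \E\big[|\Cl|\wedge u\big]\le2M^{an}+2\,\E\big[\,|\Cl|\wedge u\,;\,|K_n|>\delta k_n\big]\,.\]
\end{lemma}
\begin{proof}
Fix $\eta$ and an $n$-box $B$, and let $B^{j}$ be the $j$-box containing $B$. Let $x\in B$ and condition on $K=K_n(x)$. The rest of $\Cl(x)$ consists of clusters of $\eta\setminus K$ that are joined to $K$ by edges of level greater than $n$. Cluster sizes increase with the configuration, and $s\mapsto s\wedge u$ is subadditive. Hence
\[ \E_\eta\big[|\Cl(x)|\wedge u\bigm|K\big]\le|K|\Big(1+\sum_{j>n}J_j\sum_{y\in B^j}\E_\eta\big[|\Cl(y)|\wedge u\big]\Big)\,.\]
The expression in parentheses is the same for all $x\in B$. Restrict to the event $|K|\le\delta k_n$ and sum over $x\in B$. By Proposition~\ref{P: small}(a), the factor $|K|$ contributes at most $T_n(\delta k_n)\le k_n^2/4\beta$, whatever $\eta$ is. Now average over $\eta$, divide by $M^n$ and use \eqref{eq: long edges}. We get
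\[ \E\big[\,|\Cl|\wedge u\,;\,|K_n|\le\delta k_n\big]\le\frac{M^{an}}{4\beta}+\frac12\,\E\big[|\Cl|\wedge u\big]\,,\]
and the lemma follows.
\end{proof}

\begin{proof}[Proof of the upper bounds in Theorem~\ref{T: main}]
Let $1\le k\le k_*$. Since $k_*\le k_N$, there is an $n<N$ with $k_n\le k\le k_{n+1}$. Lemma~\ref{L: through large} with $u=k$ and Lemma~\ref{L: hot} give
\[ \Pp(|\Cl|\ge k)\le\frac{2M^{an}}k+2q_n\le C_L\,k^{-\gamma}\,.\]
This is \eqref{eq: main upper}. The upper bound in \eqref{eq: main box} is immediate from Lemma~\ref{L: hot}, and $\lambda\E|\Cl|\le1$ is \eqref{eq: balance}.
\end{proof}

\subsection{Lower bounds in the stationary state}

\begin{lemma}\label{L: burning rate}
If $M$ and $k_*$ are large enough then $\varphi\ge(\beta-1)/4\beta$.
\end{lemma}
\begin{proof}
Suppose not. By Markov's inequality, with probability at least $1/2$ a given $1$-box contains at least $M(\beta+1)/2\beta$ trees. The edges of level $1$ then form an Erd\H{o}s--R\'enyi graph of mean degree at least $(\beta+1)/2-o(1)$ as $M\to\infty$. Such a graph has a giant component \cite{ER}, so $r_1\ge c$. This contradicts Lemma~\ref{L: hot} when $M$ and $k_*$ are large.
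\end{proof}

\begin{lemma}\label{L: largest}
If $M$ and $k_*$ are large enough, then every $n$-box $B$ with $k_n\le ck_*$ satisfies $1+\E R(B)\ge ck_n/D_n$.
\end{lemma}
\begin{proof}
Let $S(\eta)=\E_\eta\sum_K|K|^2$, where $K$ ranges over the $n$-clusters in $B$. In the stationary state, the mean rate at which fires decrease $S$ equals the mean rate at which growth increases it.

Suppose that lightning strikes the tree $y$. Given $\Cl(y)$, the graph on $\eta\setminus\Cl(y)$ has its original law. So the expected decrease of $S$ is the expected sum of $|K|^2$ over the $n$-clusters $K\subseteq\Cl(y)\cap B$. Summing over $y$, the mean rate of decrease is
\[ \lambda M^n\,\E\big[\,|K_n|\,|\Cl|\,\big]\;\ge\;\delta k_nM^n\,\lambda\,\E\big[\,|\Cl|\,;\,|K_n|>\delta k_n\big]\,.\]
By Lemma~\ref{L: through large} with $u=\infty$ and \eqref{eq: balance}, the right side is at least $\delta k_nM^n(\varphi/2-\lambda M^{an})$. We have $\lambda M^{an}\le(k_n/k_*)^{1-\gamma}$. So by Lemma~\ref{L: burning rate} the mean rate of decrease is at least $ck_nM^n$, provided $k_n/k_*$ is below a small constant.

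Now add a tree at a vacant site $x\in B$. Condition on the $n$-clusters of $\eta$ in $B$. Let their sizes be $u_j$, and let $p_j$ be the probability that the new tree is joined to the $j$th of them by an edge of level at most $n$. The expected increase in the sum of the squared sizes is
\begin{equation}\label{eq: gain}
1+2\sum_jp_ju_j+\sum_{j\ne l}p_jp_lu_ju_l\,.
\end{equation}
We compare this with two probes at $x$, joined to the sets of clusters indexed by $U$ and $U'$. By \eqref{eq: long edges} we have $\prod_j(1-p_j)\ge e^{-2\beta}$, and the probes are not joined to each other with probability at least $e^{-2\beta}$. If they are not joined and $U\cap U'=\emptyset$, then $K\ne K'$ and
\[ |K||K'|=\Big(1+\sum_{j\in U}u_j\Big)\Big(1+\sum_{l\in U'}u_l\Big)\,.\]
For $j\ne l$ we have $\Pp(j\in U,\,l\notin U,\,U'=\{l\})\ge e^{-2\beta}p_jp_l$. Similarly $\Pp(j\in U,\,U'=\emptyset)\ge e^{-2\beta}p_j$, and the same holds with $U$ and $U'$ exchanged. Comparing term by term, \eqref{eq: gain} is at most $e^{4\beta}$ times the conditional expectation of $|K||K'|\one(K\ne K')$.

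Thus growth increases $S$ at a rate of at most $e^{4\beta}\mathcal{S}(B)$. By Proposition~\ref{P: growth}, the mean of this rate is at most $CD_nM^n(1+\E R(B))$. Comparing the two rates proves the lemma.
\end{proof}

\begin{proof}[Proof of the lower bounds in Theorem~\ref{T: main}]
The lower bound on $\lambda\E|\Cl|$ is Lemma~\ref{L: burning rate}. Choose $A_0$ so large that $D_n\le k_n^{\varepsilon/4}$ for all $n$, and then choose $L_0$ so large that $\varepsilon<1$. Lemma~\ref{L: largest} now gives a constant $c_1>0$ such that
\[ 1+\E R(B)\ge c_1k_n^{1-\varepsilon/4}\qquad\text{whenever }k_n\le ck_*\,.\]
For large $k_*$ this contains the lower bound in \eqref{eq: main box}.

Let $1\le k\le k_*^{1-\varepsilon}$, and take the least $n\ge0$ with $c_1k_n^{1-\varepsilon/4}\ge4k$. Then $k_n\le C_Lk^{1/(1-\varepsilon/4)}$, which is at most $ck_*$ once $k_*$ is large enough. In particular $n\le N$. In an $n$-box $B$, the number of trees in $n$-clusters of size at least $k$ is at least $R(B)-k$. Therefore
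\[ \Pp(|\Cl|\ge k)\ge\Pp(|K_n|\ge k)\ge\frac{\E R(B)-k}{M^n}\ge\frac{c_1}2\,k_n^{-\gamma-\varepsilon/4}\ge c_L\,k^{-\gamma-\varepsilon}\,,\]
where the last step uses $(\gamma+\varepsilon/4)/(1-\varepsilon/4)\le\gamma+\varepsilon$. This proves \eqref{eq: main lower}.
\end{proof}

\end{document}
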